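\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sech}{\operatorname{sech}}

\title{Nonlinear dispersive decay near periodic waves of the generalized Korteweg--de Vries equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dispersive decay of the linearization of a generalized Korteweg--de Vries equation about a periodic traveling wave persists at the nonlinear level on an almost optimal time scale. The wave is assumed to be dispersively spectrally stable in the sense of Audiard, Rodrigues and Sun. Its amplitude and the smooth nonlinearity are otherwise arbitrary, and integrability is not used. Up to a modulation of the phase, smooth integrable perturbations of size $\eps$ decay like $\eps t^{-1/3}$ and follow the linearized flow until time $\eps^{-3+\sigma}$, for any $\sigma>0$. Cnoidal waves show that the exponent $3$ cannot be improved.
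\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Outline}

Consider the generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\p_tu+\p_x(\p_x^2u+f(u))=0,\qquad x\in\R,
\end{equation}
with $f$ smooth, and one of its periodic traveling waves. We ask what becomes of a small localized perturbation of this wave.

The linearized problem is well understood. Extending the analysis of cnoidal waves by Rodrigues \cite{R}, Audiard, Rodrigues and Sun \cite{ARS} isolated a condition on the spectrum, called dispersive spectral stability, under which linearized perturbations decay like $t^{-1/3}$ up to a space-time modulation of the phase. They also checked this condition for small waves with positive Benjamin--Feir index. For parabolic systems, linear estimates of this kind lead to nonlinear asymptotic stability \cite{JNRZ}. Here, as pointed out in \cite{R}, the decay is too slow for a direct argument. Indeed the nonlinearity is quadratic, and $\int_0^T\eps t^{-1/3}\dd t$ stops being small at $T=\eps^{-3/2}$.

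The nonlinear results known to us for localized perturbations concern the integrable case. Mikikits-Leitner and Teschl \cite{MT} obtained long-time asymptotics on finite-gap backgrounds by inverse scattering. Recently Bukieda and de Rijk \cite{BdR} proved that cnoidal waves are stable in $H^2(\R)$ for all time, up to phase modulation. Their theorem gives boundedness rather than decay. It requires a conserved functional with nonnegative Hessian at the wave, which they take from the KdV hierarchy. For a general $f$ no such functional is known, and the Hessian of the Hamiltonian is indefinite at every periodic wave.

Decay for all time cannot hold in general, since arbitrarily small perturbations may contain solitons. The meaningful question is how long the linear theory remains valid. For the KdV equation about the \emph{zero} solution, Ifrim, Koch and Tataru \cite{IKT} showed that localized data of size $\eps$ decay at the linear rate for $t\ll\eps^{-3}$, and that this is optimal. Their proof uses the scaling symmetry and the conservation laws of KdV. Neither is available about a periodic wave of \eqref{gkdv}, and two new obstacles appear: the phase does not decay, and Bloch waves have three-wave resonances.

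We show that the answer is nevertheless the same, up to an arbitrarily small power of $\eps$, for every dispersively spectrally stable wave and every $f$. To our knowledge, this is the first nonlinear decay estimate about a periodic wave of a non-integrable equation \eqref{gkdv}.

\subsection*{Main results}

After a change of frame and a rescaling, which replace $f$ by a multiple of $f(u)-cu$, the wave is a nonconstant stationary solution $U$ of period $2\pi$. The linearized equation is $\p_tw=Lw$, where
\[
L=\p_x\cH,\qquad \cH=-\p_x^2-f'(U).
\]
Let $L_\xi=e^{-i\xi x}Le^{i\xi x}$ act on $L^2(\R/2\pi\Z)$. Following \cite{ARS}, we call $U$ \emph{dispersively spectrally stable} if the following holds.
\begin{enumerate}
\item[(D1)] All eigenvalues of all $L_\xi$, $\xi\in\R$, are purely imaginary.
\item[(D2)] Nonzero eigenvalues are simple, and their second derivatives in $\xi$ do not vanish.
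\item[(D3)] Zero is an eigenvalue only for $\xi\in\Z$, and then has multiplicity three. At $\xi=0$, the three curves $i\om_1(\xi),i\om_2(\xi),i\om_3(\xi)$ through it have distinct first derivatives and nonzero third derivatives.
\end{enumerate}
We allow initial perturbations that contain a phase shift between $-\infty$ and $+\infty$:
\begin{equation}\label{data}
u_0(y-\psi_0(y))=U(y)+z_0(y),\qquad \|z_0\|_{W^{S,1}}+\|\psi_0'\|_{W^{S,1}}\le\eps .
\end{equation}
For convenience we always assume that all derivatives of $z_0$ and $\psi_0'$ are integrable. The choice $\psi_0=0$ gives $u_0=U+z_0$.

\begin{thm}[Nonlinear decay]\label{thm1}
Let $U$ be dispersively spectrally stable, $r\in\mathbb N$ and $0<\sigma\le1$. There exist $S$, $\eps_0$ and $C$ with the following property. If $u_0$ satisfies \eqref{data} with $0<\eps\le\eps_0$, then the solution of \eqref{gkdv} exists for $0\le t\le\eps^{-3+\sigma}$ and may be written
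\begin{equation}\label{ansatz}
u(t,y-\psi(t,y))=U(y)+z(t,y),
\end{equation}
where, on this whole time interval,
\begin{align}
\|(z,\p_y\psi,\p_t\psi)(t)\|_{H^r(\R)}&\le C\eps,\label{main1}\\
\|(z,\p_y\psi,\p_t\psi)(t)\|_{W^{r,\infty}(\R)}&\le C\eps\,(1+t)^{-1/3}.\label{main2}
\end{align}
Moreover the solution of $\p_tw=Lw$ with datum $z_0+\psi_0U'$ has a decomposition $z^{\rm lin}+\psi^{\rm lin}U'$, depending linearly on $(z_0,\psi_0)$, such that
\begin{equation}\label{main3}
\|(z-z^{\rm lin},\p_y\psi-\p_y\psi^{\rm lin})(t)\|_{W^{r,\infty}(\R)}\le C\eps^{2-\sigma/4}.
\end{equation}
\end{thm}

Estimates \eqref{main1} and \eqref{main2} are the nonlinear counterparts of the two parts of \cite[Theorem~1.2]{ARS}, under the same spectral assumption. The error in \eqref{main3} is $o(\eps(1+t)^{-1/3})$ uniformly on the time interval, so the linearized flow gives the leading part of the solution throughout.

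In the original variables, \cite[Theorem~1.1]{ARS} states that (D1)--(D3) hold for waves of speed close to $c_0$ and profile close to a constant $\underline u_0$, provided that $f'(\underline u_0)>c_0$ and
\[
f''(\underline u_0)^2-3f'''(\underline u_0)\,(f'(\underline u_0)-c_0)>0 .
\]
Theorem~\ref{thm1} therefore applies unconditionally to all these waves. They include small cnoidal waves, for which our second result shows that \eqref{main2} fails when $t\gg\eps^{-3}$.

\begin{thm}[Optimality]\label{thm2}
Let $f$ be a polynomial of degree two, $U$ a periodic wave and $S\in\mathbb N$. There is $c>0$ such that, for all small $\eps$, some datum satisfying \eqref{data} generates a global solution with the following property. At every time, every pair $(z,\psi)$ satisfying \eqref{ansatz} obeys $\|z\|_{L^\infty}+\|\p_y\psi\|_{L^\infty}\ge c\,\eps^2$.
\end{thm}

We do not reach the endpoint time $c\,\eps^{-3}$, and we prove optimality of the exponent only through this example, not for each individual wave.

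The proof of Theorem~\ref{thm1} starts from the remark that $\eps t^{-1/3}\gg\eps^2$ for $t\ll\eps^{-3}$. Hence the nonlinear correction need not be shown to decay. It is enough to keep it of size almost $\eps^2$, which can be done in spaces based on $L^2$. Three structural facts make this possible. First, (D1)--(D3) determine the global shape of the dispersion relation, and imply that three resonant Bloch waves never share a group velocity, except for three long waves on the same curve. Second, the conservation laws for mass and momentum give a null structure at the zero eigenvalue. Third, the derivative losses caused by the change of variable in \eqref{ansatz} are affordable up to frequency about $\eps^{-1/2}$, and an energy estimate shows that higher frequencies are not excited.

Several tools come from earlier work. The modulated formulation is that of \cite{JNRZ,R}, and the desingularization of the Jordan block at zero is taken from \cite{R,ARS}. We use Bourgain spaces \cite{B,KPV} and convolution estimates in the style of \cite{T1}. Sorting resonances by group velocities is the point of view of \cite{GMS}. Our low-frequency weight parallels the $\dot H^{\pm1/2}$ norms of \cite{IKT}, and our energy estimate is in the spirit of the modified energies of \cite{PTV}.

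\medskip

Section~\ref{s:pre} collects the spectral and algebraic preliminaries. Theorem~\ref{thm1} is proved in Section~\ref{s:decay} and Theorem~\ref{thm2} in Section~\ref{s:opt}. Standard facts on large eigenvalues are recalled in Appendix~\ref{s:app}.

\section{Preliminaries}\label{s:pre}

In this section and the next one we assume (D1)--(D3). We write $\hat g(k)=\frac1{2\pi}\int e^{-iky}g(y)\dd y$ and $\check g(\xi,y)=\sum_{n\in\Z}e^{iny}\hat g(\xi+n)$, so that $g=\int_{-1/2}^{1/2}e^{i\xi y}\check g(\xi,y)\dd\xi$. The scalar product $\la\cdot,\cdot\ra$ of periodic functions is averaged over a period and antilinear in its first argument. We set $\la k\ra=1+|k|$, and $\la n\ra^{-\infty}$ stands for $C_j\la n\ra^{-j}$ with $j$ arbitrary.

\subsection*{The dispersion relation}

\begin{lem}\label{l:omega}
There are an integer $p\ge1$ and a continuous odd function $\om:\R\to\R$, smooth away from $\pm p$, such that the eigenvalues of $L_\xi$, with multiplicity, are $i\om(k)$, $k\in\xi+\Z$. On each side of each of the \emph{critical points} $0,\pm p$, the function $\om$ is a translate of one of the $\om_j$, and these are odd. The slope $\om'$ is increasing on $(0,\infty)$, with a positive jump at $p$. With $d(k)=\min(1,\operatorname{dist}(k,\{0,\pm p\}))$,
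\begin{equation}\label{om}
|\om(k)|\gtrsim d(k),\qquad |\om'(k)|\lesssim\la k\ra^2,\qquad \om''(k)\asymp d(k)\la k\ra\quad(k>0,\ k\ne p).
\end{equation}
\end{lem}

\begin{proof}
By (D1) and (D2), each nonzero eigenvalue $i\om$ of some $L_\xi$ extends to a smooth real function $\om(\xi)$ on a maximal interval where it does not vanish. We call this function an arc, and identify arcs that differ by an integer translation. Arcs are strictly convex or strictly concave, and by Lemma~\ref{l:hf} they are bounded on bounded intervals. So at a finite endpoint an arc tends to $0$, and this endpoint is an integer.

Toward an infinite endpoint an arc is eventually strictly monotone. It is then unbounded, because the spectrum of $L_\xi$ is discrete, and so it is eventually a translate of the function $\om_\infty$ of Lemma~\ref{l:hf}. It is convex and positive if the endpoint is $+\infty$, concave and negative if the endpoint is $-\infty$. Hence exactly one arc extends to $+\infty$, and its left endpoint is finite.

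By (D3), three arcs have a finite left endpoint, so there are two bounded arcs. Since $L$ is real, $\om(\xi)\mapsto-\om(-\xi)$ permutes the arcs. It reverses convexity, so it exchanges the bounded ones. The convex one is negative on an interval $(0,p)$, with end slopes $c_1<0<c_2$. The concave one is positive on $(0,p)$ and starts with slope $c_2$. If the initial slope $c_3$ of the arc extending to $+\infty$ were less than $c_2$, these two positive arcs would cross, contradicting simplicity. Thus $c_3>c_2$.

We define $\om$ by the convex bounded arc on $(0,p)$, by the unbounded arc on $(p,\infty)$, and by oddness. Each $\om_j$ is odd since the symmetry preserves slopes. Finally \eqref{om} follows from (D2), (D3) and Lemma~\ref{l:hf}.
\end{proof}

As $\om'$ is even, integrating $\om''$ between $|k|$ and $|k'|$ gives
\begin{equation}\label{sep}
|\om'(k)-\om'(k')|\gtrsim
\begin{cases}d(k')^2&\text{if }d(k)\le d(k')/2,\\ 1&\text{if }\big||k|-|k'|\big|\ge1/2.\end{cases}
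\end{equation}

\subsection*{Resonances}

Consider triples with $k_1+k_2+k_3=n\in\Z$ and $\la k_j\ra\lesssim K$. Set
\[
\Omega=\om(k_1)+\om(k_2)+\om(k_3).
\]
The notation $\lesssim_K$ allows a loss $CK^{C'}$, where the exponent $C'$ is an absolute constant. We call two sets of slopes \emph{separated} if their distance is $\gtrsim_K1$.

\begin{lem}\label{l:res}
There is $c_*>0$ such that, on the set $|\Omega|<c_*$, the two largest of the numbers $d(k_j)$ are comparable. This set splits into $\lesssim_K1$ parts, each of one of the following types.
\begin{enumerate}
\item[(E)] $|\Omega|\gtrsim_Kd(k_1)d(k_2)d(k_3)$.
\item[(T)] The $k_j$ range in three intervals on which the slopes $\om'$ are pairwise separated.
\item[(S)] All $d(k_j)\gtrsim_K1$. Two of the $k_j$ range in one interval on which $\om$ is smooth and $|\om''|\gtrsim_K1$. The third ranges in another interval, and the slopes on the two intervals are separated.
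\end{enumerate}
\end{lem}

\begin{proof}
If two of the $d(k_j)$ are much smaller than the third, then the third frequency is close to an integer that is not critical, and $|\Omega|\gtrsim1$. This proves the first claim. Fix a small $c_0>0$, and let $h=cK^{-2}$ with $c$ much smaller than $c_0$.

Suppose first that all $d(k_j)\le c_0$. Then each $k_j$ is a critical point plus $\xi_j$, and $\xi_1+\xi_2+\xi_3=0$. If the three modes lie on the same curve $\om_l$, oddness and (D3) give $|\Omega|\asymp|\xi_1\xi_2\xi_3|$. If exactly two lie on the same curve, then $|\Omega|$ is comparable to the $|\xi_j|$ of the remaining one. Both cases are of type (E). If the three curves are distinct we have type (T).

Suppose next that, say, $d(k_2)>c_0$ and $d(k_1)\le h$. Then $k_2+k_3=l-\xi_1$ with $l\in\Z$ and $|\xi_1|=d(k_1)$. If $l\ne0$, then $\Omega=\om(k_2)-\om(k_2-l)+O(c)$. The difference is bounded away from zero, by (D2) and compactness for bounded frequencies, and by the growth of $\om$ for large ones. So this does not occur if $c$ and $c_*$ are small. If $l=0$, the mean value theorem and \eqref{sep} give $|\Omega|\gtrsim|\xi_1|$, which is type (E).

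Suppose finally that all $d(k_j)>h$. Partition into cubes of side $h'=c'hK^{-2}$, with $c'$ small. If some $|k_i+k_j|\le4h'$ at a point of the cube, or if all three frequencies are within $10h'$ of each other at a point of the cube, then $|\Omega|\gtrsim h$ on it by \eqref{om}. This is type (E). Otherwise all pairs but at most one satisfy $\big||k_i|-|k_j|\big|\ge4h'$ on the cube, so their slopes differ by $\gtrsim hh'$. An exceptional pair satisfies $|k_i-k_j|\le6h'$. This gives type (T) or (S).
\end{proof}

\subsection*{Phase and amplitudes}

Fix $\xi_0>0$ small. A function is \emph{band-limited} if its Fourier transform is supported in $[-\xi_0,\xi_0]$. For $|\xi|\le\xi_0$, let $\Pi_\xi$ be the spectral projector of $L_\xi$ on its three small eigenvalues. Set $\rho_\xi=\Pi_\xi^*U'/\la U',\Pi_\xi^*U'\ra$ and
\[
\widehat{\Psi w}(\xi)=\one_{|\xi|\le\xi_0}\,\la\rho_\xi,\check w(\xi)\ra .
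\]
The operator $\Psi$ is real, and $\Psi(\psi U')=\psi$ for band-limited $\psi\in L^2$. It is the product of a sharp Fourier cutoff and an operator with rapidly decaying kernel, so it is bounded on $L^q$ for $1<q<\infty$.

We consider pairs $(z,\psi)$ such that $z$ and $\varphi=\p_y\psi$ belong to $L^2$, and we write $w=z+\psi U'$. Since $LU'=0$, the function $Lw$ depends only on $(z,\varphi)$. The pair is \emph{normalized} if $\varphi$ is band-limited and $\Psi z=0$. Any pair can be normalized without changing $w$: with $\psi^{\rm hi}=\one_{|D|>\xi_0}\psi\in L^2$, replace $\psi$ by
\begin{equation}\label{normalize}
\psi-\psi^{\rm hi}+\Psi(z+\psi^{\rm hi}U').
\end{equation}

A \emph{symbol} is a function $P(k,y)$, periodic in $y$ and smooth for $k$ outside a finite set, with all derivatives bounded. By Fourier expansion in $y$, the operator $a\mapsto\int e^{iky}P(k,y)a(k)\dd k$ maps $\la k\ra^{-s}L^2$ to $H^s$, and $F\mapsto\int e^{-iky}P(k,y)F(y)\dd y$ maps $H^s$ to $\la k\ra^{-s}L^2$.

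\begin{lem}\label{l:amp}
There are operators $\cR,\cR^\sharp$ of the second kind, with symbols $P^*,P^\sharp$, such that the \emph{amplitude} $a=\cR z+\cR^\sharp\varphi$ depends only on $w$ and has the following properties.
\begin{enumerate}
\item If $\p_tw=Lw+F$, then $\p_ta=i\om a+\cR F$.
\item For normalized pairs, each of $z$, $\varphi$ and $\chi_1:=\Psi Lw$ has the form $\int e^{iky}P(k,y)a(k)\dd k$. Moreover $\hat\varphi(\xi)$ and $\hat\chi_1(\xi)$ are bounded combinations of $a(\xi)$ and $a(\xi\pm p)$.
\item If $k$ is a critical point plus $\xi$, $|\xi|\le\xi_0$, then $e^{-iky}P^*(k,y)=e^{-i\xi y}(\alpha(k)+\beta(k)U+O(\xi))$, with $\alpha,\beta$ bounded and a remainder that is $O(\xi)$ in every periodic $C^l$ norm.
\end{enumerate}
\end{lem}

\begin{proof}
Assume first $w\in L^2$. If $d(k)>\xi_0$, let $a(k)$ be the coordinate of $\check w(\xi)$ along an eigenfunction associated with $i\om(k)$. We choose it piecewise smoothly in $k$, and as in Lemma~\ref{l:hf} for large $k$. For $|\xi|\le\xi_0$ these eigenfunctions are orthogonal to $\rho_\xi$, so they contribute to $z$ only.

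The functions $1$ and $U$ lie in $\ker L_0^*$ and are orthogonal to $U'$. So the scalar products with $\rho_\xi,1,U$ are coordinates on $\operatorname{Ran}\Pi_\xi$, and the dual basis $(e_1,e_2,e_3)$ satisfies $e_1=U'+O(\xi)$. We have
\[
\la1,L_\xi g\ra=i\xi\la1,\cH_\xi g\ra,\qquad
\la U,L_\xi g\ra=i\xi\la U,\cH_\xi g\ra-\la\cH_\xi U',g\ra,\qquad \cH_\xi U'=-2i\xi U''+\xi^2U'.
\]
Hence the last two rows of the matrix of $L_\xi$ in this basis are $O(\xi)$, and its first column is $(O(\xi),O(\xi^2),O(\xi^2))$. It follows that the vector
\begin{equation}\label{slow}
\big(i\xi\la\rho_\xi,\check w\ra,\ \la1,\Pi_\xi\check w\ra,\ \la U,\Pi_\xi\check w\ra\big)
\end{equation}
evolves by a matrix $i\xi D_\xi$ with $D_\xi$ smooth. The eigenvalues $\om_j(\xi)/\xi$ of $D_\xi$ are distinct at $\xi=0$, so $D_\xi$ is smoothly diagonalizable. We take the coordinates of \eqref{slow} in an eigenbasis as the three remaining amplitudes. This defines $a=\cR w$ and proves (1). It also proves (3), because $\Pi_\xi^*1=1+O(\xi)$ and $\Pi_\xi^*U=U+O(\xi)$.

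For a normalized pair, the first entry of \eqref{slow} is $\hat\varphi$. If the other two are $\zeta_2,\zeta_3$, then $\Pi_\xi\check w-\hat\psi U'=\hat\varphi\,(e_1-U')/(i\xi)+\zeta_2e_2+\zeta_3e_3$. Also $\hat\chi_1$ is the first entry of $D_\xi$ applied to \eqref{slow}. With the completeness part of Lemma~\ref{l:hf}, this gives (2).

Lastly, write $P^*U'=\sum_n\gamma_n(k)e^{iny}$. Then $\gamma_n(k)\to0$ as $k\to n$. For critical $n$ this follows from (3), and for other $n$ from the orthogonality of $U'$ to dual eigenfunctions with nonzero eigenvalue. So $P^\sharp=\sum_n\gamma_n(k)e^{iny}/(i(k-n))$ is a symbol, and $\cR(\psi U')=\cR^\sharp\varphi$. The statements extend to $\psi\notin L^2$ by density.
\end{proof}

In particular $\|\la k\ra^sa\|_{L^2}\asymp\|z\|_{H^s}+\|\varphi\|_{L^2}$ for normalized pairs.

Let $a_0$ be the amplitude of a pair $(z_0,\psi_0)$ as in \eqref{data}. Integrating by parts, we write $a_0(k)$ as $(1+ik)^{-S}$ times a sum of integrals of $e^{-iky'}$, a symbol, and a derivative of order at most $S$ of $z_0$ or $\psi_0'$. By \eqref{om} and (D3), van der Corput's lemma applies on each unit interval of $k$, with the third derivative near critical points and the second elsewhere. Thus, uniformly in $K_*>0$,
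\begin{equation}\label{lindecay}
|a_0(k)|\lesssim\eps\la k\ra^{-S},\qquad
\Big\|\int_{|k|\le K_*}e^{i(ky+t\om)}P(k,y)a_0(k)\dd k\Big\|_{W^{S-2,\infty}}\lesssim\eps\la t\ra^{-1/3}
\end{equation}
for every symbol $P$. This is the linear decay of \cite{R,ARS}.

\subsection*{The modulated equation}

In \eqref{ansatz}, set $v=U+z$, $\chi=\p_t\psi$ and $J=1-\varphi$. Then \eqref{gkdv} becomes $E=0$, where
\[
E=\p_tv+\chi J^{-1}\p_yv+J^{-1}\p_y\big((J^{-1}\p_y)^2v+f(v)\big).
\]
The linear part of $E$ is $\p_tw-Lw$. So the equation reads
\begin{equation}\label{eqw}
\p_tw=Lw+\cN,\qquad \cN=\cN^0-\chi g,\qquad g=J^{-1}(\p_yz+\varphi U').
\end{equation}
Here $\cN^0$ is a smooth function of $\p_y^{\le3}z$ and $\p_y^{\le2}\varphi$, periodic in $y$, that vanishes to second order. It contains $\p_y^3z$ only through $(1-J^{-3})\p_y^3z$. If the pair is normalized at all times, applying $\Psi$ to \eqref{eqw} gives
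\begin{equation}\label{chi}
\chi=\chi_1+\Psi\cN .
\end{equation}

Let $\cN_2$ be the quadratic part of $\cN$, with $\chi$ replaced by $\chi_1$. Its only terms with more than one derivative on $z$ add up to $-3\p_y(\varphi\,\p_y^2z)$. By Lemma~\ref{l:amp},
\[
(\cR\cN_2)(-k_3)=\sum_{n\in\Z}\ \int_{k_1+k_2+k_3=n}q_n(k_1,k_2)\,a(k_1)a(k_2)\dd k_1
\]
with symmetric coefficients $q_n$.

\begin{lem}\label{l:null}
If all $\la k_j\ra\lesssim K$, then $|q_n|\lesssim\la n\ra^{-\infty}K^3\min(1,d(k_3)+|\Omega|)$.
\end{lem}

\begin{proof}
The bound by $\la n\ra^{-\infty}K^3$ is clear, so let $d(k_3)\le\xi_0$. For arbitrary $(z,\psi)$, with $\p_x=J^{-1}\p_y$ and $G'(v)=vf'(v)$,
\begin{align*}
JE&=\p_t(Jv)+\p_y\big(\chi v+\p_x^2v+f(v)\big),\\
JvE&=\p_t(\tfrac12Jv^2)+\p_y\big(\tfrac12\chi v^2+v\p_x^2v-\tfrac12(\p_xv)^2+G(v)\big).
\end{align*}
Evaluate the quadratic parts of these identities on the sum of two elementary normalized solutions of $\p_tw=Lw$, with modes $k_1$ and $k_2$. For such solutions the linear part of $E$ vanishes and $\chi=\chi_1$. So both $\cN_2$ and $U\cN_2$ have the form $\p_t(\cdots)+\p_y(\cdots)$. On the cross term, $\p_t$ acts as $i(\Omega-\om(k_3))$, and $|\om(k_3)|\lesssim d(k_3)$. Tested against $e^{-i\xi y}$ with $|\xi|=d(k_3)$, the derivative $\p_y$ acts as $i\xi$. We conclude by Lemma~\ref{l:amp}(3).
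\end{proof}

\section{Nonlinear decay -- proof of Theorem~\ref{thm1}}\label{s:decay}

Throughout this section
\[
T=\eps^{-3+\sigma},\qquad \delta=\eps T^{1/3}=\eps^{\sigma/3},\qquad \eta=\eps^2\delta^{-1/4},\qquad K_*=\eps^{-1/2}\delta^{1/2}.
\]
We shall use repeatedly that
\begin{equation}\label{numbers}
\eta T^{1/3}=\eta K_*^2=\eps\delta^{3/4},\qquad \eta T^{2/3}=\delta^{7/4},\qquad \eps K_*\le\delta,\qquad K_*\le T^{1/4}.
\end{equation}
We choose, in this order, a large integer $s\ge r+4$, a small $\kappa>0$, a large $S$ and a small $\eps_0$. The notation $\lessapprox$ allows a loss $T^{C\kappa}$ with $C$ absolute, which absorbs powers of $\log T$. The notation $\lessapprox_K$ allows also the loss of $\lesssim_K$.

\subsection*{Choice of the phase}

Let $\bar u=U\circ(\mathrm{id}-\psi_0)^{-1}$. Then $u_0-\bar u$ and $\p_x(\p_x^2\bar u+f(\bar u))$ lie in $H^\infty$. The classical energy method \cite{K} gives a unique local solution with $u-\bar u\in C(H^\infty)$, which continues as long as $\|u\|_{W^{1,\infty}}$ stays bounded.

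We first normalize the initial pair. Let $\psi_0+\zeta^0$ be the phase given by \eqref{normalize}, so that $\|\zeta^0\|_{H^{S-1}}\lesssim\eps$. We look for $\psi(0)=\psi_0+\zeta$ with $\zeta=\zeta^0+\zeta^1$ and $\zeta^1\in L^2$ band-limited. Define $y'$ by $y'-\psi_0(y')=y-\psi(0,y)$. Then $y'-y=-\zeta/(1-\tilde\varphi_0)$, where $\tilde\varphi_0$ is the mean of $\psi_0'$ between $y$ and $y'$. Therefore
\[
z(0)=U(y')-U(y)+z_0(y')=z_0-\zeta U'+R(\zeta),
\]
where each term of $R(\zeta)$ contains two factors that are $O(\eps)$ in $H^{S-2}$. The condition $\Psi z(0)=0$ reads $\zeta^1=\Psi R(\zeta^0+\zeta^1)$, and is solved by contraction in $L^2$. We obtain a normalized pair with amplitude
\begin{equation}\label{init}
a(0)=a_0+\cR R,\qquad \|R\|_{H^{S-2}}+\|R\|_{L^1}\lesssim\eps^2 .
\end{equation}

Next we determine $\psi(t)$ by $\Psi\p_tz=0$, that is,
\[
\chi+\Psi(\chi g)=\Psi\big((\p_tu)(t,y-\psi)\big).
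\]
While $\|g\|_{L^\infty}$ and $\|\varphi\|_{L^\infty}$ are small, this is a locally Lipschitz differential equation for the band-limited function $\psi(t)-\psi(0)\in L^2$. The pair stays normalized, and $\p_ta=i\om a+\cR\cN$.

\subsection*{Growth of high Sobolev norms}

\begin{lem}\label{l:high}
Assume that $\|(z,\varphi)\|_{H^3}\lesssim\eps$ and $\|(z,\varphi)\|_{W^{3,\infty}}\lesssim\eps\la t\ra^{-1/3}$ on $[0,T']$, where $T'\le T$. If $j\ge1$ and $3j+6\le S$, then $\|z\|_{H^{3j+4}}\lesssim\eps\,(K_*\delta^{1/2})^{3j+1}$ on $[0,T']$.
\end{lem}

\begin{proof}
The function $V=\p_tu$ satisfies $\|V\|_{L^2}\lesssim\eps$ and $\|V\|_{L^\infty}\lesssim\eps\la t\ra^{-1/3}$. It solves $\p_tV=\p_x\cH_uV$, where $\cH_u=-\p_x^2-f'(u)$. Consider
\[
E_j=\int\big(\cH_u(\p_x\cH_u)^jV\big)\,(\p_x\cH_u)^jV\dd x .
\]
It would be conserved if $\cH_u$ did not depend on time, so its derivative comes only from $\p_t\cH_u=-f''(u)V$. Eliminate high derivatives of $u$ by means of $\p_x^3u=-V-f'(u)\p_xu$. Then $E_j-\|\p_x^{3j+1}V\|_{L^2}^2$ and $E_j'$ are sums of integrals
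\[
\int\Phi(u,\p_xu,\p_x^2u)\prod_{i=1}^l\p_x^{c_i}V\dd x,\qquad \sum_ic_i\le6j,
\]
with $\Phi$ smooth, $l\ge2$ in the first case and $l\ge3$ in the second. Integrating by parts, we may assume that all $c_i\le3j$. By the H\"older and Gagliardo--Nirenberg inequalities, each integral is $\lesssim\|V\|_{L^\infty}^{l-2}\|V\|_{H^{3j}}^2$.

Let $A=\sup_{[0,T']}\|V\|_{H^{3j+1}}$. Since $1+\int_0^{T'}\|V\|_{L^\infty}\dd t\lesssim\eps T^{2/3}=K_*^2\delta$, interpolation gives
\[
A^2\lesssim\eps^2+K_*^2\delta\ \eps^{2/(3j+1)}A^{6j/(3j+1)},
\]
so $A\lesssim\eps(K_*\delta^{1/2})^{3j+1}$. Finally $\p_y^3z+J^3V(t,y-\psi)$ is a smooth function of $y$, $\p_y^{\le2}z$ and $\p_y^{\le2}\varphi$ that vanishes when $(z,\varphi)=0$. As $\varphi$ is band-limited, Moser's estimates give $\|z\|_{H^{3j+4}}\lesssim A+\|z\|_{H^{3j+3}}+\eps$. We conclude by interpolation.
\end{proof}

\subsection*{Function spaces and a priori assumptions}

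Let $b=\frac12+\kappa$. For functions of $(t,k)$, with a tilde denoting the Fourier transform in time, set
\[
\|A\|_{X^b}=T^{-1/2}\big\|\la T(\tau-\om(k))\ra^b\tilde A\big\|_{L^2_{\tau,k}},\qquad \|F\|_Y=T\|F\|_{X^{b-1}} .
\]
The following facts are standard after rescaling time by $T$; see \cite[Section~2.6]{T2}. The space $Y$ is dual to $X^{1-b}$. Multiplication by the indicator function of a time interval, or by a test function of $t/T$, is bounded on $X^{1-b}$. We have $\|A\|_{L^\infty_tL^2_k}\lesssim\|A\|_{X^b}$ and $\|F\|_Y\lesssim T^{1/4}\|F\|_{L^{4/3}_tL^2_k}$. If $\vartheta$ is a Schwartz function and $F$ is supported in $0\le t\le T$, then
\begin{equation}\label{duhamel}
\Big\|\vartheta(t/T)\Big(e^{it\om}A_0+\int_0^te^{i(t-t')\om}F(t')\dd t'\Big)\Big\|_{X^b}\lesssim\|A_0\|_{L^2}+\|F\|_Y .
\end{equation}
We fix an even Schwartz function $\vartheta\ne0$ such that $\hat\vartheta\ge0$ is supported in $[-1,1]$. Then $\vartheta>0$ on $[0,1]$.

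We partition $[-K_*,K_*]$ symmetrically into $O(\log T)$ intervals $I$, called \emph{blocks}. The points $0,\pm p,\pm(p+1)$ are endpoints, and the partition is the same near the three critical points. On each block, $\max(d(k),T^{-2})$ and $\max(|k|,p+1)$ vary by a factor at most $2$. Their suprema are denoted by $N_I$ and $K_I$, and $|I|\lesssim N_IK_I$. The sets where $d\le T^{-2}$ on one side of a critical point are blocks, called the \emph{smallest} ones; on all other blocks $d\asymp N_I$. Our weight is
\[
m(N)=\min\big(N^{-1/2},\,T^{1/3}N^{1/2}\big),\qquad\text{so that}\quad N^{1/2}\le m(N)\le T^{1/6}.
\]

On $[0,T']$, $T'\le T$, we split $a=a^{\rm free}+a^{\rm forced}+a^{\rm tail}$, where $a^{\rm tail}=\one_{|k|>K_*}a$ and
\[
a^{\rm free}=\one_{|k|\le K_*}e^{it\om}a_0,\qquad
a^{\rm forced}=\one_{|k|\le K_*}\Big(e^{it\om}\cR R+\int_0^te^{i(t-t')\om}\one_{[0,T']}\cR\cN\dd t'\Big).
\]
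These two formulas make sense for all $t\in\R$. We assume that $u$ and the normalized pair exist on $[0,T']$, and that
\begin{gather}
\|\one_I\cR R\|_{L^2}+\|\one_{[0,T']}\one_I\cR\cN\|_Y\le\eta\,K_I^{-s}m(N_I)\quad\text{for every block }I,\label{H1}\\
\sup_{[0,T']}\|\la k\ra^{s+3}a^{\rm tail}\|_{L^2}\le\eps^{100}.\label{H2}
\end{gather}
Our goal is to recover both bounds with a factor $\frac12$.

By \eqref{duhamel} and the Cauchy--Schwarz inequality on each block,
\begin{equation}\label{forcedL1}
\|\la k\ra^{s-1}a^{\rm forced}\|_{L^1}\lesssim\eta\log T,\qquad
\|\la k\ra^{s+2}a^{\rm forced}\|_{L^2}\lesssim\eta\,(K_*^2+T^{1/6})\log T .
\end{equation}
With \eqref{lindecay} and \eqref{numbers}, this yields on $[0,T']$
\begin{equation}\label{apriori}
\|(z,\varphi,\chi_1)\|_{H^{s+2}}\lesssim\eps,\qquad \|(z,\varphi,\chi_1)\|_{W^{s-1,\infty}}\lesssim\eps\la t\ra^{-1/3}.
\end{equation}
By \eqref{eqw} and \eqref{chi}, $\|\Psi\cN\|_{L^q}\lesssim\|\cN^0-\chi_1g\|_{L^q}$ for $q=2$ and $q=1/\kappa$. Bernstein's inequality then gives
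\begin{equation}\label{PsiN}
\|\Psi\cN\|_{L^2}\lesssim\eps^2\la t\ra^{-1/3},\qquad \|\Psi\cN\|_{W^{s,\infty}}\lessapprox\eps^2\la t\ra^{-2/3}.
\end{equation}

\subsection*{Convolution estimates}

A \emph{piece} on a block $I$, with modulation $M\ge1/T$, is a function $F(\tau,k)\ge0$ supported where $k\in I$ and $|\tau-\om(k)|\le M$. We set $\|F\|_*=M^{1/2}\|F\|_{L^2}$. We distinguish three kinds:
\begin{itemize}
\item the \emph{free} piece $F=\eps T\hat\vartheta(T(\tau-\om(k)))\one_I(k)$, with $M=1/T$;
\item \emph{forced} pieces, for which $\|F\|_*\le\eta\,m(N_I)$;
\item \emph{test} pieces, for which $\|F\|_*\le1$.
\end{itemize}
Free and forced pieces are called \emph{inputs}. By \eqref{numbers}, they satisfy
\begin{equation}\label{size}
\|F\|_*\lesssim\eps(N_IK_I)^{1/2},\qquad\text{and}\qquad \|F\|_*\le\eta T^{1/6}\ \text{ if $F$ is forced.}
\end{equation}

Let $F_1,F_2$ be inputs and $F_3$ a test piece, with parameters $I_j,N_j,K_j,M_j$, and let $K=\max K_j$. For a subset $\Gamma$ of $\{k\in I_1\times I_2\times I_3:k_1+k_2+k_3=n\}$, set
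\[
\cI=\int_\Gamma\int_{\tau_1+\tau_2+\tau_3=0}F_1F_2F_3 .
\]
The integrand vanishes unless $|\Omega|\le3\max M_j$. For $\{i,j,l\}=\{1,2,3\}$, define
\[
\nu_l=T\sup_{k_l,\lambda}\big|\{k_i:\ k\in\Gamma,\ |\Omega-\lambda|\le1/T\}\big| .
\]
If $k_i$ and $k_j$ range in intervals on which their slopes differ by at least $\gamma$, then $\nu_l\lesssim1/\gamma$.

\begin{lem}\label{l:conv}
For every $l$,
\begin{align}
\cI&\lesssim M_l^{-1/2}\nu_l^{1/2}\,\|F_1\|_*\|F_2\|_*,\label{A}\\
\cI&\lesssim M_l^{-1/2}\big(T\min_j|I_j|\big)^{1/2}\|F_1\|_*\|F_2\|_* .\label{B}
\end{align}
If $F_1$ is free, then
\begin{equation}\label{C}
\cI\lesssim\eps\,(\nu_2\nu_3)^{1/2}\|F_2\|_* .
\end{equation}
If $F_j$ is an input and $F$ is any piece, then
\begin{equation}\label{D}
\|F_j*F\|_{L^2}\lessapprox_K\eps\min(N_j^{-1/2},T^{1/6})\,\|F\|_* .
\end{equation}
\end{lem}

\begin{proof}
For fixed $(\tau_l,k_l)$, the set of $(\tau_i,k_i)$ in the support of the integrand has measure $\lesssim\min(M_i,M_j)\,\nu_l\max(M_i,M_j)$. By the Cauchy--Schwarz inequality, the convolution of $F_i$ and $F_j$ restricted to $\Gamma$ has $L^2$ norm $\lesssim\nu_l^{1/2}\|F_i\|_*\|F_j\|_*$. This gives \eqref{A}. Since $\nu_l\le T\min(|I_i|,|I_j|)$, it also gives \eqref{B}, unless $I_l$ is the shortest block. In that case we use $\sup_k\|(F_i*F_j)(\cdot,k)\|_{L^2_\tau}\lesssim T^{1/2}\|F_i\|_*\|F_j\|_*$.

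For \eqref{C}, regard $F_1$ as a kernel on the supports of $F_2$ and $F_3$. Its integral over $(\tau_3,k_3)$ is $\lesssim\eps\nu_2M_3$, and its integral over $(\tau_2,k_2)$ is $\lesssim\eps\nu_3M_2$. We apply Schur's test.

For \eqref{D}, van der Corput's lemma gives, on blocks other than the smallest ones,
\[
\sup_y\Big|\int_Ie^{i(ky+t\om)}\dd k\Big|\lesssim\min\big(|I|,(N_I|t|)^{-1/2}\big),
\]
and the bound by $|I|$ holds on all blocks. Denote by $F^\vee$ the inverse space-time Fourier transform. If $F_j$ is free, we get $\|F_j^\vee\|_{L^2_tL^\infty_y}\lessapprox_K\eps\min(N_j^{-1/2},N_jT^{1/2})$. We combine this with $\|F^\vee\|_{L^\infty_tL^2_y}\lesssim\|F\|_*$.

By a $TT^*$ argument, the same kernel bound gives $\|F_j^\vee\|_{L^4_tL^\infty_y}\lesssim N_j^{-1/4}\|F_j\|_*$ outside the smallest blocks. Since $\|F^\vee\|_{L^4_tL^2_y}\lesssim T^{1/4}\|F\|_*$,
\begin{equation}\label{strich}
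\|F_j*F\|_{L^2}\lesssim T^{1/4}N_j^{-1/4}\|F_j\|_*\|F\|_* .
\end{equation}
If $F_j$ is forced and $N_j\ge T^{-1/3}$, the right-hand side is $\lesssim\eta T^{1/3}N_j^{-1/2}\|F\|_*$, which suffices. If $N_j<T^{-1/3}$, we use instead $\|F_j*F\|_{L^2}\lesssim(TN_j)^{1/2}\|F_j\|_*\|F\|_*$ and \eqref{size}.
\end{proof}

\subsection*{Quadratic terms, up to a loss of derivatives}

The following estimate is the core of the proof.

\begin{prop}\label{p:quad}
For all inputs $F_1,F_2$, all test pieces $F_3$ and all $n\in\Z$,
\[
\int_{k_1+k_2+k_3=n}\int_{\tau_1+\tau_2+\tau_3=0}|q_n|\,F_1F_2F_3\ \lessapprox_K\ \la n\ra^{-\infty}\eps^2\,m(N_3).
\]
\end{prop}

\begin{proof}
We omit the factor $\la n\ra^{-\infty}$. Let $l$ be an index with largest modulation, taking $l=3$ whenever possible. Let $C_0$ be a large constant.

\smallskip
\emph{Step 1: the region $|\Omega|\ge\min(C_0K^2N_3,c_*)$.} Here Lemma~\ref{l:null} gives $|q_n|\lesssim_K\min(1,|\Omega|)\lesssim M_l^{1/2}$. So it suffices to show
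\begin{equation}\label{goal1}
M_l^{1/2}\,\cI\lessapprox_K\eps^2\min(1,T^{1/3}N_3^{1/2}).
\end{equation}

If $l\ne3$, then $M_l>1/T$, so $F_l$ is forced. Applying either \eqref{D} to the other input or \eqref{B}, we get
\[
M_l^{1/2}\,\cI\lessapprox_K\eta T^{1/6}\cdot\eps\min\big(T^{1/6},(TN_3)^{1/2}\big)=\eta\delta\min(1,T^{1/3}N_3^{1/2}),
\]
and $\eta\delta\le\eps^2$.

Let $l=3$. Applying \eqref{D} to the input with the larger $N_j$, and \eqref{size} to the other, we get
\begin{equation}\label{prod}
\|F_1*F_2\|_{L^2}\lessapprox_K\eps^2\big(\min(N_1,N_2)/\max(N_1,N_2)\big)^{1/2}.
\end{equation}
This proves \eqref{goal1} when $N_3\ge T^{-2/3}$, so let $N_3<T^{-2/3}$. If one input is forced, \eqref{B} gives the bound $\eta\delta T^{1/3}N_3^{1/2}$ as above.

Suppose that both inputs are free. By \eqref{numbers}, $K^2N_3$ is small, so $|\Omega|\ge C_0K^2N_3$. This forces $|k_1+k_2|\ge\frac12$, since otherwise $|k_1+k_2|\le N_3$ and $|\Omega|\lesssim K^2N_3$. We claim that $\nu_3\lesssim T^{2/3}$. If $k_1$ and $k_2$ have opposite signs, then $\nu_3\lesssim1$ by \eqref{sep}. If they have the same sign, then at fixed $k_3$ the second derivative of $\Omega$ has constant sign and modulus $\gtrsim d(k_1)$. The set $d(k_1)\le T^{-1/3}$ has measure $\lesssim T^{-1/3}$, and so does the part of $\{|\Omega-\lambda|\le1/T\}$ outside it. This proves the claim. The restricted convolution of $F_1$ and $F_2$ is thus $\lesssim\eps^2T^{2/3}$ pointwise, and its integral in $\tau$ is $\lesssim_K\eps^2$. Its $L^2$ norm over $k_3\in I_3$ is therefore $\lesssim_K\eps^2T^{1/3}N_3^{1/2}$, which proves \eqref{goal1}.

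\smallskip
On the remaining region, $|q_n|\lesssim_KN_3$ and Lemma~\ref{l:res} applies. We label the inputs so that $N_1\le N_2$. Since the two largest $N_j$ are comparable, $N_3\lesssim N_2$.

\smallskip
\emph{Step 2: type} (E). We have $M_l\gtrsim_KN_1N_2N_3$; if one of the blocks is a smallest one, this follows from $M_l\ge1/T$. We claim that
\begin{equation}\label{goal2}
\cI\lessapprox_KM_l^{-1/2}\eps^2(N_1/N_2)^{1/2}.
\end{equation}
For $l=3$ this is \eqref{prod}. For $l=1$, apply \eqref{D} to $F_2$ and \eqref{size} to $F_1$. For $l=2$ and $N_1>N_3/4$, we have $N_1\asymp N_2$ and we exchange the roles of the inputs. For $l=2$ and $N_1\le N_3/4$, we have $N_3\asymp N_2$. Then $\nu_2\lesssim N_2^{-2}$ by \eqref{sep}, and \eqref{goal2} follows from \eqref{A} and \eqref{size}.

Using the two lower bounds on $M_l$, we deduce
\[
N_3\,\cI\lessapprox_K\eps^2\min\big(N_3^{1/2}N_2^{-1},\,N_3T^{1/2}\big)\lesssim\eps^2m(N_3).
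\]
In the last step we use the first entry if $N_3\ge T^{-1/3}$, and the second otherwise.

\smallskip
\emph{Step 3: type} (T). All $\nu_j\lesssim_K1$. If one input is free, \eqref{C} gives $N_3\cI\lesssim_K\eps^2N_3$. If both are forced, \eqref{A} gives
\[
N_3\,\cI\lesssim_KN_3T^{1/2}\cdot\eta T^{1/6}\cdot\eta N_2^{-1/2}\lesssim\eta\,\delta^{7/4}N_3^{1/2}\le\eps^2m(N_3).
\]

\smallskip
\emph{Step 4: type} (S). All $m(N_j)$ are comparable to $1$ up to powers of $K$, so we need $\cI\lessapprox_K\eps^2$. Two of the $\nu_j$ are $\lesssim_K1$. The remaining one, for which the two close frequencies vary, is $\lesssim_KT^{1/2}$. If both inputs are forced, \eqref{A} gives the bound $T^{1/2}\eta^2\le\eps^2$. If exactly one is forced, \eqref{C} gives the bound $\eps T^{1/4}\eta\le\eps^2$. If both are free and the close pair contains $k_3$, we apply \eqref{C} with the other input as the kernel, and get $\eps^2$.

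There remains the generation of a second harmonic: both inputs are free, and $k_1$ is close to $k_2$. Put $h=(n-k_3)/2$. The function $k_1\mapsto\om(k_1)+\om(2h-k_1)$ has a nondegenerate critical point at $h$. So the restricted convolution $G$ of $F_1$ and $F_2$ satisfies
\[
G(\tau,2h)\lesssim_K\eps^2\big(|\tau-2\om(h)|+1/T\big)^{-1/2},
\]
and vanishes unless $|\tau|\lesssim K^3$. The map $(\tau,k_3)\mapsto(\tau-2\om(h),\tau+\om(k_3))$ is injective, and its Jacobian has modulus $|\om'(k_3)-\om'(h)|\gtrsim_K1$. Hence the $L^2$ norm of $G$ over $|\tau+\om(k_3)|\le M_3$ is $\lesssim_K\eps^2(M_3\log T)^{1/2}$. As $\|F_3\|_{L^2}\le M_3^{-1/2}$, the proof is complete.
\end{proof}

\subsection*{Quadratic terms, without loss}

\begin{prop}\label{p:N2}
If $s$ and $S$ are large enough, then $\|\one_{[0,T']}\one_I\cR\cN_2\|_Y\lessapprox\eps^2K_I^{-s}m(N_I)$ for every block $I$.
\end{prop}

\begin{proof}
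Terms containing $a^{\rm tail}$ are $O(\eps^{100})$ in $H^s$ by \eqref{H2}. They are negligible because $m\gtrsim T^{-2/3}$. In the other terms we multiply each of the two factors by $\vartheta(t/T)$. We pair the result with a function in the unit ball of $X^{1-b}$, on which we place the factor $\one_{[0,T']}\vartheta(t/T)^{-2}$.

Take moduli of Fourier transforms, and decompose into blocks and dyadic modulations. By \eqref{lindecay}, the free part on a block $I_j$ is bounded by $CK_j^{-S}$ times the free piece. By \eqref{H1} and \eqref{duhamel}, the forced part is bounded by $CK_j^{-s}$ times a sum of forced pieces. The conjugate of the test function is bounded by a sum of test pieces on $I_3=-I$, with coefficients $C(TM_3)^\kappa$. By \eqref{B}, terms with a modulation larger than $T^{40}$ are negligible. What remains is a logarithmic number of terms for each $n$, and $(TM_3)^\kappa\lessapprox1$.

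Label the inputs so that $K_1\le K_2$. Note that $K_3\lesssim\la n\ra K_2$. Let $C_2$ be a large constant, and call a term \emph{exceptional} if
\[
F_2\text{ is forced},\qquad K_2\ge C_2K_1^2,\qquad K_2/8\le K_3\le8K_2 .
\]
For any other term, either $F_2$ is free, or $K_2\lesssim K_1^2$, or $\la n\ra\gtrsim K$. The fixed power of $K$ lost in Proposition~\ref{p:quad} is then absorbed by $K_2^{s-S}$, by $K_1^{-s}$, or by $\la n\ra^{-\infty}$, respectively. This is where we fix $s$. So these terms obey the required bound.

For exceptional terms, $K\asymp K_2\asymp K_3$ and $N_2=N_3=1$. The weight $K_2^{-s}$ matches $K_3^{-s}$, and $K_1^{-s}$ absorbs fixed powers of $K_1$, so we omit these factors and $\la n\ra^{-\infty}$. We shall obtain the bound $\delta\eta\le\eps^2$. The slopes on $I_2$ and $I_3$ are of order $K^2$, much larger than on $I_1$, so
\[
\nu_2,\nu_3\lesssim K^{-2}.
\]

Consider first the terms with at most one derivative on the high-frequency factor. Their coefficients are $O(K)$. If $F_1$ is free we use \eqref{C}, and if it is forced we use \eqref{A} with $l=3$. This gives
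\begin{equation}\label{semilin}
K\,\cI\lesssim\eps K^{-1}\eta+T^{1/2}\cdot\eta T^{1/6}\cdot\eta\lesssim\delta\eta .
\end{equation}

There remains $\p_y(\varphi\,\p_y^2z)$, whose coefficient is $O(K^3)$. Here we keep together the three modes that make up $\varphi$, all of which have $K_1=p+1$. For a function $g$ of $(t,y)$, write $g^\vartheta$ for the space-time Fourier transform of $\vartheta(t/T)g$. We must bound
\[
K^3\int|\varphi^\vartheta(\tau_1,\xi)|\,F_2F_3\qquad\text{over}\quad\xi+k_2+k_3\in\Z,\quad\tau_1+\tau_2+\tau_3=0,
\]
with $\xi$ restricted to a block of parameter $N_1$. Let $c>0$ be small.

Suppose that $M_l\ge cK^2N_1$ for $l=2$ or $l=3$. This always holds on a smallest block, since $K^2T^{-2}\le1/T$. Then \eqref{A} and \eqref{size} give the bound
\[
K^3(K^2N_1)^{-1/2}K^{-1}\cdot\eps N_1^{1/2}\eta=\eps K\eta\lesssim\delta\eta .
\]

Suppose instead that $M_2,M_3<cK^2N_1$. Then $TK^2N_1\ge1$ and $|\xi|\asymp N_1$. Since $|k_2+k_3|\ge|\xi|$, we have $|\om(k_2)+\om(k_3)|\gtrsim K^2N_1$, and hence $|\tau_1|\gtrsim K^2N_1$. By \eqref{chi}, the extension of $\varphi$ to all times satisfies $\p_t\varphi=\p_y(\chi_1+\one_{[0,T']}\Psi\cN)$. Therefore
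\[
K^3|\varphi^\vartheta|\lesssim K|\chi_1^\vartheta|+K\,|(\one_{[0,T']}\Psi\cN)^\vartheta|+K^2(TN_1)^{-1/2}|\varphi^{\vartheta'}| .
\]
The first term is covered by \eqref{semilin}. For the second, \eqref{PsiN} and \eqref{strich} give the bound
\[
K\cdot\eps^2T^{1/6}\cdot T^{1/4}\eta\lesssim\eps^{1/4}\delta^{7/4}\eta .
\]
The function $\varphi^{\vartheta'}$ is bounded by inputs in the same way as $\varphi^\vartheta$. So \eqref{A} with $l=3$ bounds the third term by $K^2(TN_1)^{-1/2}\cdot T^{1/2}K^{-1}\cdot\eps N_1^{1/2}\eta=\eps K\eta\lesssim\delta\eta$.
\end{proof}

\subsection*{Higher-order terms}

\begin{prop}\label{p:N3}
The remainder $\cN_3=\cN-\cN_2$ satisfies $\|\one_{[0,T']}\one_I\cR\cN_3\|_Y\lessapprox\eps^2\delta\,K_I^{-s}m(N_I)$ for every block $I$.
\end{prop}

\begin{proof}
By \eqref{eqw} and \eqref{chi},
\[
\cN_3=\varphi^2h(\varphi)\,\p_y^3z-(\Psi\cN)g+\cN_3',
\]
where $h$ is smooth, and $\cN_3'$ is a smooth function of $y$, $\p_y^{\le2}z$, $\p_y^{\le2}\varphi$ and $\chi_1$ that vanishes to third order.

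By \eqref{apriori} and \eqref{PsiN}, $\|\cN_3\|_{L^1}\lesssim\eps^3\la t\ra^{-1/3}$. Since $\cR$ maps $L^1$ to $L^\infty$, on blocks with $N_I<T^{-1/3}$ the norm to be estimated is
\[
\lesssim T^{1/4}N_I^{1/2}\|\cN_3\|_{L^{4/3}_tL^1_y}\lesssim\eps^3T^{2/3}N_I^{1/2}=\eps^2\delta\,m(N_I).
\]

On the other blocks $m\ge1$, and it suffices to show $T^{1/4}\|\cN_3\|_{L^{4/3}_tH^s_y}\lessapprox\eps^3T^{1/3}$. Let $z^\sharp$ be the part of $z$ that comes from $a^{\rm forced}$ on blocks with $K_I$ larger than a large constant. Then $\|z-z^\sharp\|_{H^{s+3}}+\|z^\sharp\|_{H^{s+2}}\lesssim\eps$. Moser's estimates, \eqref{apriori} and \eqref{PsiN} give
\[
\|\cN_3\|_{H^s}\lessapprox\eps^3\la t\ra^{-2/3}+\eps\la t\ra^{-1/3}\|\varphi\,\p_y^{s+3}z^\sharp\|_{L^2}.
\]
The first term contributes $\eps^3T^{1/3}$. For the second, expand the symbol of $z^\sharp$ in Fourier series in $y$. We use the $L^2$ convolution bound from the proof of \eqref{A}, with $\nu\lesssim K_I^{-2}$, and obtain
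\[
\|\varphi\,\p_y^{s+3}z^\sharp\|_{L^2([0,T']\times\R)}\lessapprox\sum_IK_I^{s+3}\cdot K_I^{-1}\cdot\eps\cdot\eta K_I^{-s}\lessapprox\eps\,\eta K_*^2\le\eps^2 .
\]
Since $\la t\ra^{-1/3}\in L^4_t$, the second term contributes $\lessapprox\eps^3T^{1/4}$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm1}}

By \eqref{init}, $\|\one_I\cR R\|_{L^2}\lesssim\eps^2K_I^{-s}N_I^{1/2}$. Together with Propositions~\ref{p:N2} and~\ref{p:N3}, this bounds the left-hand side of \eqref{H1} by $C'T^{C\kappa}\eps^2K_I^{-s}m(N_I)$. We fix $\kappa$ so that $T^{C\kappa}\le\delta^{-1/8}$, which is a condition on $\sigma$ only. For small $\eps$, we then recover \eqref{H1} with a factor $\frac12$.

By \eqref{apriori}, Lemma~\ref{l:high} applies and gives
\[
\|\la k\ra^{s+3}a^{\rm tail}\|_{L^2}\lesssim\eps K_*^s\,\delta^{(3j+1)/2}.
\]
As $\delta=\eps^{\sigma/3}$, we recover \eqref{H2} with a factor $\frac12$ by taking $j$, and hence $S$, large enough.

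Both assumptions hold strictly at $T'=0$, and their left-hand sides are continuous in $T'$. By \eqref{apriori}, the solution and its phase can be continued beyond any time up to which the assumptions hold. So they hold with $T'=T$.

Estimates \eqref{main1} and \eqref{main2} now follow from \eqref{apriori}, \eqref{chi} and \eqref{PsiN}. Let $(z^{\rm lin},\psi^{\rm lin})$ be the normalized decomposition of the linear solution, whose amplitude is $e^{it\om}a_0$. Then
\[
a-e^{it\om}a_0=a^{\rm forced}+a^{\rm tail}-\one_{|k|>K_*}e^{it\om}a_0 .
\]
By \eqref{forcedL1}, \eqref{H2} and \eqref{lindecay}, the left-hand side of \eqref{main3} is $\lesssim\eta\log T\lesssim\eps^{2-\sigma/4}$. This completes the proof. \qed

\section{Optimality -- proof of Theorem~\ref{thm2}}\label{s:opt}

After rescaling $u$ we may assume $f(u)=3u^2-cu$. We use the solitons on a cnoidal background found in \cite{KM}, in the form given in \cite{HMP}.

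For small real $\mu$, let $g(\cdot;\mu)$ be the positive periodic solution, of mean one, of
\[
\big((\p_x+\mu)^2+U+\lambda(\mu)\big)g=0 .
\]
Both $g$ and $\lambda$ are smooth in $\mu$, and $\lambda$ is even. Set $g_\pm=g(\cdot;\pm\mu)$. We rely on two classical facts \cite{KM,HMP}. First, by Hermite's solution of the Lam\'e equation, $U+2\p_x^2\log g(\cdot;\mu)$ is a translate $U(\cdot+\alpha(\mu))$ of $U$. The shift $\alpha$ can be chosen smooth, because $U$ is not constant. Second, by the Darboux transformation, there are real numbers $\gamma_\pm$ such that
\[
u=U+2\p_x^2\log\big(e^{\mu x+\gamma_+t}g_++e^{-\mu x+\gamma_-t}g_-\big)
\]
solves \eqref{gkdv}.

Take $\mu>0$. Put $\ell=\frac12\log(g_+/g_-)$, which is $O(\mu)$ with all its derivatives. Put also $x_t=(\gamma_--\gamma_+)t/(2\mu)$, $\theta=\mu(x-x_t)+\ell$ and $\alpha_\pm=\alpha(\pm\mu)$. Then
\begin{align}
u&=U+\p_x^2\log(g_+g_-)+2\p_x^2\log\cosh\theta\label{sol1}\\
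&=\beta\,U(x+\alpha_+)+(1-\beta)\,U(x+\alpha_-)+2(\mu+\ell')^2\sech^2\theta,\qquad\beta=\tfrac12(1+\tanh\theta).\label{sol2}
\end{align}

\subsection*{Size of the datum}

Let $\beta_0(y)=\frac12(1+\tanh\mu y)$ and $\psi_0=\beta_0\alpha_++(1-\beta_0)\alpha_-$. We have $\alpha_+-\alpha_-=O(\mu)$ and, at $t=0$, $\beta(y-\psi_0)-\beta_0(y)=O(\mu\sech^2\mu y)$. Expand \eqref{sol2} at $x=y-\psi_0(y)$ around $U(y)$. The first-order term is $(\beta-\beta_0)(\alpha_+-\alpha_-)U'$. The remainder is of order $\mu^2\big(\beta(1-\beta_0)^2+(1-\beta)\beta_0^2+\sech^2\mu y\big)$. Hence $z_0$ and $\psi_0'$ are $O(\mu^2\sech^2\mu y)$, and so are all their derivatives. Thus \eqref{data} holds with $\eps=C_S\mu$.

\subsection*{Lower bound}

Let $W(x)=e^{-x^2}$, let $\bar U$ be the mean of $U$, and consider
\[
Q=\int(u(t,x)-\bar U)\,W(\mu(x-x_t))\dd x .
\]
In \eqref{sol1}, the periodic part of $u-\bar U$ has mean zero and contributes $O(\mu^2)$. Integrating the last term by parts twice, and using $\ell=O(\mu)$, we find
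\[
Q=2\mu\int W\sech^2\dd x+O(\mu^2).
\]

Now suppose that \eqref{ansatz} holds at time $t$, with $\gamma=\|z\|_{L^\infty}+\|\p_y\psi\|_{L^\infty}\le\frac12$. Changing variables,
\[
Q=\int(U(y)-\bar U)\,W(\mu(y-\psi-x_t))\dd y+O(\gamma/\mu).
\]
We integrate by parts three times, each time taking the periodic primitive with mean zero and discarding the term that contains $\p_y\psi$. This shows that the last integral is $O(\gamma+\mu^2)$. Comparing the two expressions of $Q$ gives $\gamma\gtrsim\mu^2$, uniformly in $t$. \qed

\appendix

\section{Large eigenvalues}\label{s:app}

Finer expansions are given in \cite[Section~4]{ARS}. We include the short argument for what we use.

\begin{lem}\label{l:hf}
For real $k$ with $|k|$ large, the equation $Lw=i\om_\infty(k)w$ has a solution $e^{iky}P(k,y)$ such that $P$ is a symbol and $P=1+O(1/k)$. The same holds for the adjoint equation. The function $\om_\infty(k)-k^3+\la1,f'(U)\ra k$ is bounded with all its derivatives. The numbers $i\om_\infty(k)$, $k\in\xi+\Z$, are all the large eigenvalues of $L_\xi$, and the generalized eigenfunction expansion of $L_\xi$ converges in $L^2$.
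\end{lem}

\begin{proof}
Write $P=\sum_nP_ne^{iny}$ with $P_0=1$. The eigenvalue equation becomes
\[
\om=k^3-k\la1,f'(U)P\ra,\qquad P_n=\frac{k+n}{(k+n)^3-\om}\,(f'(U)P)_n\quad(n\ne0).
\]
Let $k$ be complex, with $|\operatorname{Im}k|\le1$ and $|\operatorname{Re}k|$ large, and let $\om=k^3+O(k)$. Then the denominator has modulus $\gtrsim|n|(|k|^2+n^2)$. The contraction principle in $L^2$ gives a solution that is holomorphic in $k$. Iterating the equation shows that $P-1=O(1/k)$ in every Sobolev norm, and Cauchy's estimates control the derivatives in $k$. The adjoint equation is treated in the same way.

Now let $|\lambda|=\varrho$ be a large circle at distance $\gtrsim\varrho^{2/3}$ from the eigenvalues of $-(\p_x+i\xi)^3$, and let $\Delta(\lambda)$ be the distance from $\lambda$ to these eigenvalues. By a Neumann series, the resolvents of this operator and of $L_\xi$ differ on the circle by $O(\varrho^{1/3}\Delta(\lambda)^{-2})$. So their spectral projectors on the disc differ by $O(\varrho^{-1/3})$. They therefore have the same rank, which shows that no large eigenvalue has been missed. They also converge strongly to the identity as $\varrho\to\infty$.
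\end{proof}

\begin{thebibliography}{JNRZ}

\bibitem[ARS]{ARS} C.~Audiard, L.~M.~Rodrigues and C.~Sun. Linear asymptotic stability of small-amplitude periodic waves of the generalized Korteweg--de Vries equations. arXiv:2306.00376.

\bibitem[B]{B} J.~Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II. The KdV equation. \emph{Geom. Funct. Anal.} 3 (1993), 209--262.

\bibitem[BdR]{BdR} E.~Bukieda and B.~de Rijk. Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations. arXiv:2607.08401.

\bibitem[GMS]{GMS} P.~Germain, N.~Masmoudi and J.~Shatah. Global solutions for 3D quadratic Schr\"odinger equations. \emph{Int. Math. Res. Not.} (2009), 414--432.

\bibitem[HMP]{HMP} M.~A.~Hoefer, A.~Mucalica and D.~E.~Pelinovsky. KdV breathers on a cnoidal wave background. arXiv:2301.08154.

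\bibitem[IKT]{IKT} M.~Ifrim, H.~Koch and D.~Tataru. Dispersive decay of small data solutions for the KdV equation. arXiv:1901.05934.

\bibitem[JNRZ]{JNRZ} M.~A.~Johnson, P.~Noble, L.~M.~Rodrigues and K.~Zumbrun. Behavior of periodic solutions of viscous conservation laws under localized and nonlocalized perturbations. \emph{Invent. Math.} 197 (2014), 115--213.

\bibitem[K]{K} T.~Kato. On the Cauchy problem for the (generalized) Korteweg--de Vries equation. In \emph{Studies in applied mathematics}, Adv. Math. Suppl. Stud. 8, Academic Press, 1983, 93--128.

\bibitem[KPV]{KPV} C.~E.~Kenig, G.~Ponce and L.~Vega. A bilinear estimate with applications to the KdV equation. \emph{J. Amer. Math. Soc.} 9 (1996), 573--603.

\bibitem[KM]{KM} E.~A.~Kuznetsov and A.~V.~Mikhailov. Stability of stationary waves in nonlinear weakly dispersive media. \emph{Sov. Phys. JETP} 40 (1975), 855--859.

\bibitem[MT]{MT} A.~Mikikits-Leitner and G.~Teschl. Long-time asymptotics of perturbed finite-gap Korteweg--de Vries solutions. \emph{J. Anal. Math.} 116 (2012), 163--218.

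\bibitem[PTV]{PTV} F.~Planchon, N.~Tzvetkov and N.~Visciglia. On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds. \emph{Anal. PDE} 10 (2017), 1123--1147.

\bibitem[R]{R} L.~M.~Rodrigues. Linear asymptotic stability and modulation behavior near periodic waves of the Korteweg--de Vries equation. \emph{J. Funct. Anal.} 274 (2018), 2553--2605.

\bibitem[T1]{T1} T.~Tao. Multilinear weighted convolution of $L^2$ functions, and applications to nonlinear dispersive equations. \emph{Amer. J. Math.} 123 (2001), 839--908.

\bibitem[T2]{T2} T.~Tao. \emph{Nonlinear dispersive equations: local and global analysis}. CBMS Regional Conference Series in Mathematics 106, American Mathematical Society, 2006.

\end{thebibliography}

\end{document}
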